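\documentclass{amsart}
\usepackage{amssymb,amsthm,amsmath}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\DuBois}[1]{\underline{\Omega}{}^0_{#1}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\red}{red}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

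\begin{document}

\title[Chevalley--Warning for Du Bois Cohomology]{A Chevalley--Warning Theorem for Du Bois Cohomology in All Characteristics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X\subset\bP^N$ be defined by equations whose degrees add up to at most $N$, over a field of any characteristic or over a base of mixed characteristic. We prove that if $E$ is the reduced pre-image of $X$ on a log resolution $Y\to\bP^N$, then $H^i(Y,\cO_Y(-E))=0$ for all $i$. We also prove a version that requires no resolution. This is the integral, characteristic-free form of the level one case of the theorem of Deligne--Dimca and Esnault--Nori--Srinivas. The same method gives Kawamata--Viehweg vanishing, in every dimension and characteristic, on regular modifications of projective space and of factorial Fano complete intersections, for ample $\bQ$-divisors whose adjoint has negative degree.
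\end{abstract}
\maketitle

\section{Introduction and Background}

This paper proves a coherent form of the Chevalley--Warning theorem for arbitrarily singular schemes, with no restriction on the characteristic and without inverting any prime. As an application of the method we obtain a Kawamata--Viehweg vanishing theorem in positive and mixed characteristic.

Let $X\subset\bP^N$ be defined by forms of degrees $d_1,\dots,d_r$ with $\sum d_i\le N$. Over $\bF_q$, the number of points of $X$ is congruent to $1$ modulo $q$; see \cite{Ax} and \cite{Katz}. Over $\bC$, the corresponding statement in Hodge theory is that
\[
\bH^i(X,\DuBois{X})=0\quad\text{for } i>0,
\]
where $\DuBois{X}$ is the zeroth graded piece of the Du Bois complex. This is the first case of the theorems on Hodge type of Deligne and Dimca \cite{DD}, Esnault \cite{Esnault}, and Esnault, Nori and Srinivas \cite{ENS}. By a theorem of Schwede \cite[4.3]{Schwede}, $\DuBois{X}\simeq R\pi_*\cO_E$, where $\pi:Y\to\bP^N$ is a log resolution of $X$ that is an isomorphism away from $X$ and $E=\pi^{-1}(X)_{\red}$. The vanishing therefore says that $H^i(E,\cO_E)=0$ for $i>0$. In this form it makes sense over any base. To our knowledge it has been open whether it holds in positive or mixed characteristic. We show that it does.

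\vskip 10pt
\noindent{\textsc{Theorem \ref{Main}.}}
{\it Let $A$ be a Noetherian local domain. Let $X\subset\bP^N_A$ be defined by $r\ge1$ nonzero forms of positive degrees $d_1,\dots,d_r$, with $\sum d_i\le N$. For a modification $Y\to\bP^N_A$, let $E_Y$ be the reduced pre-image of $X$.
\begin{itemize}
\item[(i)] For every $Y$ there is a modification $Y'\to Y$ such that $H^i(Y,\cI_{E_Y})\to H^i(Y',\cI_{E_{Y'}})$ is zero for all $i$.
\item[(ii)] If $Y$ is regular and $E=E_Y$ is a simple normal crossings divisor, then $H^i(Y,\cO_Y(-E))=0$ for all $i$. If in addition $A$ is regular and excellent, then $H^0(E,\cO_E)=A$ and $H^i(E,\cO_E)=0$ for $i>0$.
\end{itemize}}
\vskip 10pt

The scheme $X$ need not be reduced, of the expected dimension, or flat over $A$. A smooth hypersurface of degree $N+1$ shows that the bound is sharp. We treat only this first level of the Ax--Katz estimate; see Section \ref{Questions}.

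The closest earlier results in characteristic $p$ have rational coefficients. Bloch, Esnault and Levine \cite{BEL} decomposed the diagonal of the complement of a singular Fano hypersurface in rational motivic cohomology. Berthelot, Bloch and Esnault \cite{BBE} recovered the congruence above from Witt vector cohomology tensored with $\bQ$. Neither theory detects $p$-torsion, so neither controls $H^i(E,\cO_E)$. Nor can one decompose the diagonal integrally. Roitman's argument with lines \cite{Roitman} introduces the denominator $\prod d_i!$, and Chatzistamatiou and Levine \cite{CL} showed that every prime $p\le\max d_i$ is needed for the generic complete intersection.

When $X$ is a hypersurface, Theorem \ref{Main}(ii) is a statement of Kawamata--Viehweg type. Such statements fail in every positive characteristic, even on smooth rational surfaces \cite{CT}; see also \cite{Totaro}. They hold for pairs that lift to $W_2$ when $p$ is at least the dimension \cite{DI}, \cite{Hara}. Recently Ishii \cite{Ishii} and Ishizuka and Yoshikawa \cite{IY} proved vanishing theorems for sequences of blow-ups at closed points, and \cite{IY} shows that local vanishing can fail once centers of positive dimension are allowed. Our second result allows arbitrary modifications and bounds the degree instead. Here is its simplest case.

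\vskip 10pt
\noindent{\textsc{Theorem \ref{KV}} (special case).}
{\it Let $\pi:Y\to\bP^N$ be a birational morphism from a smooth projective variety over any field, and let $H=\pi^*\cO(1)$. Let $L$ be an ample $\bQ$-divisor whose fractional part has simple normal crossings support. If $(K_Y+\lceil L\rceil)\cdot H^{N-1}<0$, then $H^i(Y,\cO_Y(K_Y+\lceil L\rceil))=0$ for all $i$.}
\vskip 10pt

The general statement holds over any Noetherian local domain, and $\bP^N$ may be replaced by a factorial Fano complete intersection.

The proofs use polynomial curves of large degree in place of lines. The scheme of such curves through the generic point carries a coherent sheaf whose Euler characteristic is prime to $p$, because a certain Hilbert series still has a pole after reduction modulo $p$. A trace then shows that pulling back to a suitable family of curves is injective on cohomology. On the family, the curves give a null homotopy. We carry out this argument on Riemann--Zariski spaces, so no auxiliary resolution is needed.

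Throughout, $A$ is a Noetherian local domain with fraction field $k$, for example a field or $\bZ_p$. We let $p$ be the residue characteristic of $A$ if it is positive, and any prime otherwise. Thus integers prime to $p$ are units in $A$. A \emph{modification} is a projective birational morphism of integral schemes. We abbreviate ``simple normal crossings'' to \emph{snc}, and write $\{D\}=D-\lfloor D\rfloor$.

\section{Riemann--Zariski Spaces and Traces}

Let $B$ be a domain and let $K$ be a finitely generated extension of its fraction field. A \emph{model} of $K$ over $B$ is an integral projective $B$-scheme with function field $K$. The \emph{Riemann--Zariski space} $Z(K/B)$ is the set of valuation rings $V$ of $K$ that contain $B$. The sets $\{V: a_1,\dots,a_s\in V\}$ form a basis of its topology, and its structure sheaf has stalk $V$ at $V$. It is a spectral space, and it is the cofiltered limit of the models $Y$ along the center maps $\rho_Y:Z(K/B)\to Y$; see \cite[VI, \S17]{ZS}. When $B=A$ we simply speak of models, and write $Z(K)$.

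Cohomology is continuous along cofiltered limits of spectral spaces \cite[Tag 0A37]{Stacks}. We use this in the following forms.

\begin{lemma}\label{Limits}
Let $Z=Z(K/B)$.
\begin{itemize}
\item[(i)] Cohomology on $Z$ commutes with filtered colimits. If $\cF=\varinjlim\rho_Y^{-1}\cF_Y$ for a compatible system of sheaves on a cofinal set of models, then $H^i(Z,\cF)=\varinjlim H^i(Y,\cF_Y)$. For any $\cF$ one may take $\cF_Y=\rho_{Y*}\cF$.
\item[(ii)] Let $K'/K$ be finitely generated and let $\nu:Z(K'/B)\to Z$ be the restriction map. For a sheaf $\cF$ on $Z(K'/B)$, the stalk of $R^i\nu_*\cF$ at $W$ is $H^i(Z(K'/W),\cF)$.
\end{itemize}
\end{lemma}

For (ii), note that $Z(K'/W)$ is the intersection of the pre-images of the quasi-compact open neighborhoods of $W$.

\begin{definition}
A \emph{$\bQ$-divisor} on a model $Y$ of $K$ is a rational multiple $D=\frac1nC$ of a Cartier divisor $C$, with $n>0$. It is \emph{tame} if $n$ can be chosen prime to $p$. For $K'/K$ finitely generated, let $\cO(D)$ be the subsheaf of the constant sheaf $K'$ on $Z(K')$ whose stalk at $V$ is
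\[
\{s\in K' : s^na\in V\},
\]
where $a$ is a local equation of $C$ at the center of $V$ on $Y$. We write $H^i(Z(K'),D)$ for its cohomology.
\end{definition}

If $D$ is Cartier, then $H^i(Z(K'),D)=\varinjlim H^i(Y',\cO_{Y'}(D))$ by \ref{Limits}(i), where $Y'$ runs through the models of $K'$ that map to $Y$.

\begin{lemma}\label{Roots}
Let $Y$ be a model of $K$.
\begin{itemize}
\item[(i)] Let $C_1,\dots,C_s$ be effective Cartier divisors on $Y$ and let $n$ be prime to $p$. There are a finite extension $K_1/K$ of degree prime to $p$ and a model $Y_1\to Y$ of $K_1$ on which each $C_j$ becomes $n$ times an effective Cartier divisor.
\item[(ii)] If $K_1/K$ is finite of degree prime to $p$ and $D$ is a $\bQ$-divisor on $Y$, then $H^i(Z(K),D)\to H^i(Z(K_1),D)$ is injective.
\end{itemize}
\end{lemma}
\begin{proof}
(i) Choose local equations of the $C_j$ on a finite open cover. For a prime $\ell$, a polynomial $T^\ell-a$ over a field is irreducible or has a root. Extracting one root of prime order at a time, we find $K_1/K$ of degree prime to $p$ in which all these equations have $n$-th roots. The roots are sections of $\cO$ over the pre-images of the open sets, and their ratios are units over the overlaps. These finitely many sections are regular on the corresponding open sets of some model $Y_1$.

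(ii) Let $\nu:Z(K_1)\to Z(K)$. For $W\in Z(K)$, the space $Z(K_1/W)$ is the spectrum of the integral closure of $W$ in $K_1$, and $\cO(D)$ is quasi-coherent on it. Hence $R^i\nu_*\cO(D)=0$ for $i>0$. If $a\in K$ and $s^na$ is integral over $W$, then the same is true with $s$ replaced by any conjugate, and so by its trace. Thus $[K_1:K]^{-1}\mathrm{Tr}$ splits $\cO(D)\to\nu_*\cO(D)$.
\end{proof}

We next record the standard trace splitting for perfect complexes. The use of left inverses in the derived category to transfer vanishing statements goes back to Kov\'acs \cite{Kovacs}.

\begin{lemma}\label{Trace}
Let $h:Y'\to\cY$ be a proper morphism from a scheme to a Noetherian scheme or Deligne--Mumford stack over $A$. Suppose that $Rh_*\cO_{Y'}$ is perfect, of constant rank prime to $p$. Then $H^i(\cY,M)\to H^i(Y',h^*M)$ is injective for every line bundle $M$ and every $i$.
\end{lemma}
\begin{proof}
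Put $\mathcal B=Rh_*\cO_{Y'}$. Multiplication and the trace give
\[
\cO_{\cY}\longrightarrow\mathcal B\longrightarrow R\mathcal{H}om(\mathcal B,\mathcal B)\longrightarrow\cO_{\cY}.
\]
The composition is the trace of the identity. This is the rank of $\mathcal B$, which is a unit. Now tensor with $M$ and use the projection formula.
\end{proof}

\begin{proposition}\label{SNC}
Let $Y$ be a regular model of $K$ and let $D$ be a tame $\bQ$-divisor on $Y$ such that $\Supp\{D\}$ is snc. Then
\[
H^i(Y,\cO_Y(\lfloor D\rfloor))\longrightarrow H^i(Z(K),D)
\]
is injective for all $i$.
\end{proposition}
\begin{proof}
Choose $n$ prime to $p$ with $nD$ integral. Let $q:\cY\to Y$ be the stack of $n$-th roots of the components $C_1,\dots,C_s$ of $\{D\}$, as in \cite{MO}. If $c_j$ is a local equation of $C_j$, then $\cY$ is locally the quotient of $\Spec\cO_Y[t_1,\dots,t_s]/(t_j^n-c_j)$ by $\mu_n^s$. So $\cY$ is a regular integral Deligne--Mumford stack, $q$ is proper and birational, $q^*D$ is Cartier, and $Rq_*\cO_{\cY}(q^*D)=\cO_Y(\lfloor D\rfloor)$.

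Take $K_1$ and $Y_1$ as in \ref{Roots}(i). The $n$-th roots of the $C_j$ define a morphism $Y_1\to\cY$. Hence every model $Y'\to Y_1$ of $K_1$ has a proper morphism $h:Y'\to\cY$. Since $\cY$ is regular, $Rh_*\cO_{Y'}$ is perfect, and its rank is $[K_1:K]$. By \ref{Trace}, the map
\[
H^i(Y,\cO_Y(\lfloor D\rfloor))=H^i(\cY,\cO_{\cY}(q^*D))\longrightarrow H^i(Y',\cO_{Y'}(h^*q^*D))
\]
is injective. In the limit over $Y'$ we get an injection into $H^i(Z(K_1),D)$, and it factors through $H^i(Z(K),D)$.
\end{proof}

\section{Polynomial Curves and Euler Characteristics}

The following class of field extensions behaves, for our purposes, like finite extensions of degree prime to $p$.

\begin{definition}
An extension $K'/K$ is \emph{admissible} if $K'$ is the function field of an integral projective $K$-scheme $T$ such that $\chi(T',\cO_{T'})$ is prime to $p$ for every modification $T'\to T$. Euler characteristics are computed with dimensions over $K$.
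\end{definition}

\begin{lemma}\label{Admissible}
Let $K/k$ be finitely generated, let $K'/K$ be admissible, and let $D$ be a Cartier divisor on a model of $K$. Then $H^i(Z(K),D)\to H^i(Z(K'),D)$ is injective.
\end{lemma}
\begin{proof}
Represent a class in the kernel by $\alpha\in H^i(Y,\cO_Y(D))$, for a model $Y$ of $K$. Then $\alpha$ vanishes on some model $Y'\to Y$ of $K'$. The closure of $T$ in a projective space over $Y$ is also a model of $K'$, so we may assume that $Y'$ dominates it. The generic fiber $T'$ of $Y'\to Y$ is then a modification of $T$.

By flattening \cite[5.2.2]{RG}, there is a blow-up $Y_1\to Y$ such that the strict transform $h:Y_1'\to Y_1$ is flat. The complex $Rh_*\cO_{Y_1'}$ is perfect of rank $\chi(T',\cO_{T'})$. The class $\alpha$ vanishes on $Y_1'$, so it vanishes on $Y_1$ by \ref{Trace}.
\end{proof}

Admissible extensions come from the following d\'evissage, which is of the kind used by Esnault, Levine and Wittenberg \cite{ELW}.

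\begin{lemma}\label{Devissage}
Let $P$ be a projective scheme over a field $K$. If some coherent sheaf on $P$ has Euler characteristic prime to $p$, then $P$ has a point whose residue field is admissible over $K$.
\end{lemma}
\begin{proof}
In the Grothendieck group, a coherent sheaf is an integral combination of the structure sheaves of integral closed subschemes of its support. So there is an integral closed $T\subset P$ with $p\nmid\chi(T,\cO_T)$. Choose one of least dimension. Then $p$ divides the Euler characteristic of every coherent sheaf whose support has dimension less than $\dim T$. If $b:T'\to T$ is a modification, the cone of $\cO_T\to Rb_*\cO_{T'}$ has such support. Hence $\chi(T',\cO_{T'})\equiv\chi(T,\cO_T)\pmod p$, and we take the generic point of $T$.
\end{proof}

The next proposition is the main point of the paper. Its equations are those of the Tsen--Lang argument \cite{Lang}. We count an equation or unknown of degree $a$ with multiplicity $p^{v_p(a)}$, rather than once.

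\begin{proposition}\label{Curves}
Let $w_1,\dots,w_n$ and $d_1,\dots,d_r$ be positive integers with $\sum d_i<\sum w_j$. There is an integer $e$, depending only on these numbers and on $p$, with the following property.

Let $K$ be a field and $x\in K^n$. Let $f_i\in K[X_1,\dots,X_n]$ have degree at most $d_i$ when $X_j$ has weight $w_j$. Then there are an admissible extension $K'/K$ and polynomials $\gamma=(\gamma_1,\dots,\gamma_n)\in K'[t]^n$, of degree at most $e$ and not all constant, such that
\[
\gamma(0)=x\qquad\text{and}\qquad f_i(\gamma(t))=f_i(x)\quad\text{for all } i.
\]
\end{proposition}
\begin{proof}
Put $\sigma(M)=\sum_{a=1}^Mp^{v_p(a)}$. Then
\[
\sigma(M)=M+\sum_{1\le s\le\log_pM}(p^s-p^{s-1})\left\lfloor\frac M{p^s}\right\rfloor=\Bigl(1-\frac1p\Bigr)M\log_pM+O(M).
\]
Therefore, as $u\to\infty$,
\begin{equation}\label{Count}
\sum_j\sigma(w_ju)-\sum_i\sigma(d_iu)=\Bigl(1-\frac1p\Bigr)\Bigl(\sum_jw_j-\sum_id_i\Bigr)u\log_pu+O(u).
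\end{equation}
Fix an integer $u$ for which the left side is positive, and let $e=u\max w_j$.

Let $R$ be the polynomial ring over $K$ in variables $c_{ja}$ of degree $a$, for $1\le j\le n$ and $1\le a\le w_ju$. Substitute $X_j=x_j+\sum_ac_{ja}t^a$ in $f_i$ and write the result as
\[
f_i(x)+\sum_{a=1}^{d_iu}F_{ia}t^a.
\]
Each $F_{ia}\in R$ is homogeneous of degree $a$, possibly zero. Let $\bar R=R/(F_{ia})$, and let $M_s$ be the homology modules of the Koszul complex of the $F_{ia}$. They are finitely generated graded $\bar R$-modules, and
\[
\sum_{s,a}(-1)^s\dim_K(M_s)_a\,T^a=\frac{\prod_i\prod_{a=1}^{d_iu}(1-T^a)}{\prod_j\prod_{a=1}^{w_ju}(1-T^a)}\qquad\text{in }\bZ[[T]].
\]
In $\bF_p[T]$, the polynomial $1-T^a$ vanishes to order $p^{v_p(a)}$ at $T=1$. By the choice of $u$, the reduction of this series modulo $p$ is a rational function with a pole at $T=1$. In particular it is not a polynomial. So for some $s$ there are infinitely many $a$ with $p\nmid\dim_K(M_s)_a$.

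Choose $b$ such that the Veronese subring $\bar R^{(b)}$ is generated by $\bar R_b$, and a residue class $a_0$ modulo $b$ containing infinitely many of these $a$. The $\bar R^{(b)}$-module $\bigoplus_l(M_s)_{a_0+lb}$ is finitely generated. It defines a coherent sheaf $\cF$ on $\Proj\bar R$ with $\chi(\cF(l))=\dim_K(M_s)_{a_0+lb}$ for $l\gg0$. By \ref{Devissage}, there is a point $\mathfrak P\in\Proj\bar R$ whose residue field $K'$ is admissible over $K$.

Inverting the nonzero homogeneous elements of $\bar R/\mathfrak P$ gives a Laurent polynomial ring $K'[v,v^{-1}]$, with $v$ homogeneous of positive degree. Setting $v=1$ gives a $K$-algebra map $\bar R\to K'$ under which some $c_{ja}$ is nonzero. The images of the polynomials $x_j+\sum_ac_{ja}t^a$ are the required $\gamma_j$.
\end{proof}

\begin{remark}
The count fails for lines. For one quartic in five variables and $p=2$, the left side of \eqref{Count} is $5\sigma(u)-\sigma(4u)$. This equals $-3$ for $u=1$. Since $\sigma(2^s)=2^s(1+s/2)$, it is positive for $u=128$.
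\end{remark}

\section{The Vanishing Theorem}

We begin with a computation on the projective line over a valuation ring. For complete fields of rank one, related acyclicity statements are in \cite{vdP}. The proof below is the non-Archimedean maximum principle, written so that it applies to any value group.

\begin{lemma}\label{Line}
Let $W$ be a valuation ring with fraction field $F$. Let $\phi_0=1,\phi_1,\dots,\phi_s\in F[t]$ be polynomials, not all constant, and let $m>\max\deg\phi_i$. Let $\cI$ be the subsheaf of $F(t)$ on $Z=Z(F(t)/W)$ with stalks
\[
\cI_V=\{g\in F(t): g^m\phi_i\in V\text{ for all }i\}.
\]
Then $H^i(Z,\cI)=0$ for all $i$.
\end{lemma}
\begin{proof}
By \ref{Limits}(i), it suffices to show that $\rho_{C*}\cI$ has no cohomology for each model $C$ of $F(t)$ over $W$. This sheaf is quasi-coherent, since its sections over an affine open set $\Spec B$ are the $g$ for which all $g^m\phi_i$ are integral over $B$.

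The closed fiber of $C$ has dimension at most one, by the dimension inequality for valuations. So there are two forms $s_0,s_1$ of the same positive degree with no common zero on the closed fiber, and hence none on $C$. The open sets $\{s_0\ne0\}$ and $\{s_1\ne0\}$ are affine and cover $C$. Both are nonempty, because $C$ is not affine. With $\psi=s_1/s_0$, their pre-images in $Z$ are
\[
Z_+=\{V:\psi\in V\},\qquad Z_-=\{V:\psi^{-1}\in V\}.
\]
We must show that the difference map $\cI(Z_+)\oplus\cI(Z_-)\to\cI(Z_+\cap Z_-)$ is bijective.

The points of $Z$ containing $F$ form $\bP^1_F$. Since $0<\max\deg\phi_i<m$, the sheaf $\cI$ restricts there to the ideal of the point $\infty$, which has no cohomology. This gives injectivity. It also shows that any $g\in\cI(Z_+\cap Z_-)$ can be written as $g=g_+-g_-$, where $g_\pm$ is a section of $\cO_{\bP^1_F}(-\infty)$ away from the poles of $\psi^{\pm1}$. It remains to prove that $g_\pm\in\cI_V$ for each $V\in Z_\pm$.

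Fix $V$. Embed $F(t)$, with the valuation $V$, in an algebraically closed valued field $(\Omega,|\cdot|)$ with nontrivial value group $\Gamma$, written multiplicatively. Let $a\in\Omega$ be the image of $t$. Regard $g,g_\pm,\psi,\phi_i$ as rational functions of a new variable $T$ over $\Omega$. For $b\in\Omega$ and $r\in\Gamma$, let $|\cdot|_{b,r}$ be the Gauss valuation on $\Omega(T)$, given on polynomials by
\[
\Bigl|\sum h_n(T-b)^n\Bigr|_{b,r}=\max_n|h_n|r^n.
\]
Call the sign $\pm$ \emph{allowed} at $(b,r)$ if $|\psi^{\pm1}|_{b,r}\le1$. For an allowed sign put
\[
u(b,r)=\max\bigl(1,\ \max_i|g_\pm^m\phi_i|_{b,r}\bigr).
\]
If both signs are allowed, then $|\cdot|_{b,r}$ restricts on $F(T)$ to a point of $Z_+\cap Z_-$, and so
\begin{equation}\label{Small}
|(g_+-g_-)^m\phi_i|_{b,r}\le1\quad\text{for all }i.
\end{equation}
Thus $u(b,r)$ does not depend on the allowed sign.

Let $\Sigma\subset\Omega$ be a finite set containing $a$ and the finite poles of $g_+$ and $g_-$. We claim that $u=1$ on $\Sigma\times\Gamma$. This will finish the proof. Indeed, $a$ is transcendental over $F$, so for each $h\in F(T)$ we have $|h|_{a,r}=|h(a)|$ once $r$ is small.

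For fixed $b$, the function $u(b,r)$ is of the form $cr^n$ on each of finitely many closed intervals covering $\Gamma$. For large $r$ one sign is constantly allowed. For that sign all $g_\pm^m\phi_i$ vanish at $\infty$, so $u(b,r)=1$ for large $r$. For small $r$ one sign is constantly allowed. For that sign $g_\pm$ is regular at $b$, so $u(b,r)$ is nondecreasing for small $r$. Hence, if the claim fails, $u$ attains a maximum $|c|>1$ on $\Sigma\times\Gamma$, where $c\in\Omega$. Choose a maximizer $(b,r)$ with $r$ as large as possible, and choose $i$ with $|g_\pm^m\phi_i|_{b,r}=|c|$.

The residue field of $|\cdot|_{b,r}$ is a rational function field $\kappa(\tau)$, where $\kappa$ is the residue field of $\Omega$ and $\tau$ is the class of $(T-b)/\beta$ with $|\beta|=r$. Let $h\in\kappa(\tau)^\times$ be the class of $g_\pm^m\phi_i/c$. If both signs are allowed, then \eqref{Small} gives $|g_+-g_-|_{b,r}<|g_\pm|_{b,r}$. So $h$ does not depend on the allowed sign.

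Suppose that $h$ has a pole of order $n>0$ at a point of $\kappa$. The corresponding residue disc contains some $b'\in\Sigma$, and $|\cdot|_{b',r}=|\cdot|_{b,r}$. One sign is allowed at $(b',r')$ for all $r'<r$ close to $r$, and this sign is also allowed at $(b',r)$. For such $r'$,
\[
u(b',r')\ge|g_\pm^m\phi_i|_{b',r'}=|c|\,(r/r')^n>|c|,
\]
a contradiction. Therefore $h$ is a nonzero polynomial. In the same way, for $r'>r$ close to $r$,
\[
u(b,r')\ge|c|\,(r'/r)^{\deg h}\ge|c|.
\]
This contradicts the choice of $(b,r)$ and proves the claim.
\end{proof}

We now combine this lemma with the injectivity results.

\begin{proposition}\label{Criterion}
Let $G$ be an effective Cartier divisor on a model of $K$, and let $e$ be a positive integer. Suppose that for every finite extension $K_1/K$ there are an admissible extension $K'/K_1$ and a $k$-algebra map $\gamma^*:K\to K'[t]_{(t)}$ with the following properties.
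\begin{itemize}
\item[(a)] The composition of $\gamma^*$ with evaluation at $t=0$ is the inclusion $K\subset K'$.
\item[(b)] For each $W\in Z(K')$ there are $\phi_0=1,\phi_1,\dots,\phi_s\in K'[t]$, of degree at most $e$ and not all constant, that generate the stalk of $\cO(\gamma^*G)$ at every point of $Z(K'(t)/W)$.
\end{itemize}
Then $H^i(Z(K),-\frac1mG)=0$ for all $i$ and all $m>e$ prime to $p$.
\end{proposition}
\begin{proof}
Put $D=-\frac1mG$. By \ref{Roots}(i), choose $K_1/K$ of degree prime to $p$ such that $D$ becomes Cartier on a model of $K_1$. Take $K'$ and $\gamma^*$ as in the hypothesis. By \ref{Roots}(ii) and \ref{Admissible}, the map
\begin{equation}\label{Pullback}
H^i(Z(K),D)\longrightarrow H^i(Z(K'),D)
\end{equation}
is injective. We show that it is zero.

Let $\cI=\cO(\gamma^*D)$ on $Z(K'(t))$. By (b), its restriction to each $Z(K'(t)/W)$ is a sheaf of the type in \ref{Line}. By \ref{Limits}(ii), its derived direct image on $Z(K')$ vanishes. So $H^i(Z(K'(t)),\cI)=0$ for all $i$.

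Define $\iota:Z(K')\to Z(K'(t))$ by
\[
\iota(W)=\{h\in K'[t]_{(t)}:h(0)\in W\}.
\]
This map is continuous, since the pre-image of $\{V:h\in V\}$ is either empty or $\{W:h(0)\in W\}$. By (a), its composition with the map $Z(K'(t))\to Z(K)$ induced by $\gamma^*$ is the usual restriction map. If $a\in K$ is a local equation of $G$ and $h^m/\gamma^*(a)\in\iota(W)$, then $h\in K'[t]_{(t)}$ and $h(0)^m/a\in W$. So evaluation at $0$ defines a map $\iota^{-1}\cI\to\cO(D)$. By (a) again, \eqref{Pullback} is the composition
\[
H^i(Z(K),D)\xrightarrow{\ \gamma^*\ }H^i(Z(K'(t)),\cI)\xrightarrow{\ \iota^*\ }H^i(Z(K'),D),
\]
whose middle term is zero.
\end{proof}

\begin{corollary}\label{Affine}
Give $X_1,\dots,X_n$ positive integer weights $w_j$. Let $U\subset\bA^n_k$ be defined by polynomials $f_i$ of weighted degree at most $d_i$, where $d_i>0$ and $\sum d_i<\sum w_j$. Let $K=k(x_1,\dots,x_n)$ be the residue field of a generic point of $U$, where $x_j$ is the class of $X_j$. Let $G$ be the hyperplane at infinity on the closure of $(1:x_1:\dots:x_n)$ in $\bP^n_A$, so that $\cO(G)$ is generated by $1,x_1,\dots,x_n$. Then $H^i(Z(K),-\frac1mG)=0$ for all $i$ and all sufficiently large $m$ prime to $p$.
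\end{corollary}
\begin{proof}
Given $K_1/K$, apply \ref{Curves} to $x\in K_1^n$. We obtain a morphism $\Spec K'[t]_{(t)}\to U$ that sends the closed point to the given generic point of $U$. Its source is reduced, so it factors through $\Spec K$. This defines $\gamma^*$, with $\gamma^*(x_j)=\gamma_j$. The hypotheses of \ref{Criterion} hold with $\phi_j=\gamma_j$.
\end{proof}

We can now prove the main theorem.

\begin{theorem}\label{Main}
Let $X\subset\bP^N_A$ be defined by $r\ge1$ nonzero forms $f_1,\dots,f_r$ of positive degrees $d_i$, with $\sum d_i\le N$. For a modification $Y\to\bP^N_A$, let $E_Y$ be the reduced pre-image of $X$.
\begin{itemize}
\item[(i)] For every $Y$ there is a modification $Y'\to Y$ such that $H^i(Y,\cI_{E_Y})\to H^i(Y',\cI_{E_{Y'}})$ is zero for all $i$.
\item[(ii)] If $Y$ is regular and $E=E_Y$ is an snc divisor, then $H^i(Y,\cO_Y(-E))=0$ for all $i$. If in addition $A$ is regular and excellent, then $H^0(E,\cO_E)=A$ and $H^i(E,\cO_E)=0$ for $i>0$.
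\end{itemize}
\end{theorem}
\begin{proof}
Let $K$ be the function field of $\bP^N_A$. Let $d$ be a common multiple of the $d_i$, put $F_i=f_i^{d/d_i}$, and let $G$ be the exceptional Cartier divisor of the blow-up of the ideal $(F_1,\dots,F_r)$. We check the hypotheses of \ref{Criterion} for $G$.

Let $x=(1,X_1/X_0,\dots,X_N/X_0)\in K^{N+1}$. Since $\sum d_i<N+1$, Proposition \ref{Curves} applies over any finite extension $K_1$, with all weights equal to $1$. It gives $\gamma=(\gamma_0,\dots,\gamma_N)$ with $\gamma(0)=x$ and $F_i(\gamma)=F_i(x)$. The substitution $X_j/X_0\mapsto\gamma_j/\gamma_0$ sends each nonzero polynomial over $k$ to a unit of $K'[t]_{(t)}$, as one sees by setting $t=0$. So it extends to a map $\gamma^*$ satisfying (a).

Given $W\in Z(K')$, let $c$ be one of the $F_i(x)$ that generates the $W$-module they span. Given $V\in Z(K'(t)/W)$, let $\gamma_j$ generate the $V$-module spanned by $\gamma_0,\dots,\gamma_N$. The center of $V$ then lies over the chart $X_j\ne0$. The stalk of $\cO(-\gamma^*G)$ at $V$ is generated by the elements $F_i(\gamma)/\gamma_j^d$, hence by $c/\gamma_j^d$. So the stalk of $\cO(\gamma^*G)$ is generated by
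\[
1,\ \gamma_0^d/c,\ \dots,\ \gamma_N^d/c.
\]
These polynomials do not depend on $V$, they are not all constant, and their degrees are bounded independently of $K_1$. This is (b). We conclude that $H^i(Z(K),-\frac1mG)=0$ for all large $m$ prime to $p$.

The increasing union of the sheaves $\cO(-\frac1mG)$ is the radical $\mathcal R$ of the ideal generated by $\cI_X$ on $Z(K)$. Also $\mathcal R=\varinjlim\rho_Y^{-1}\cI_{E_Y}$. By \ref{Limits}(i),
\[
\varinjlim_YH^i(Y,\cI_{E_Y})=H^i(Z(K),\mathcal R)=0.
\]
The $A$-module $\bigoplus_iH^i(Y,\cI_{E_Y})$ is finitely generated, so (i) follows.

In the situation of (ii), $\mathcal R$ is also the increasing union of the sheaves $\cO(-\frac1mE)$ for $m$ prime to $p$, and $\lfloor-\frac1mE\rfloor=-E$. By \ref{SNC}, $H^i(Y,\cO_Y(-E))$ injects into each $H^i(Z(K),-\frac1mE)$. It therefore injects into their colimit $H^i(Z(K),\mathcal R)=0$.

Consequently $H^i(E,\cO_E)\cong H^i(Y,\cO_Y)$ for all $i$. For the last assertion we use the theorem of Chatzistamatiou and R\"ulling \cite{CR} that $R\pi_*\cO_Y=\cO_P$ for a projective birational morphism $\pi:Y\to P$ of excellent regular schemes, with $P=\bP^N_A$.
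\end{proof}

\section{Applications}

We first note two direct consequences over a field. The second is an integral form of the vanishing of the Witt vector cohomology with compact supports of $\bP^N\setminus X$, as defined in \cite{BBE}.

\begin{corollary}
In Theorem \ref{Main}, let $A=k$ be a field.
\begin{itemize}
\item[(i)] If $X_{\red}$ is regular, then $H^i(X_{\red},\cO_{X_{\red}})=0$ for $i>0$.
\item[(ii)] If $k$ has characteristic $p$ and $(Y,E)$ is as in \ref{Main}(ii), then $H^i(Y,W_n\cI_E)=0$ for all $i$ and $n$, where $W_n\cI_E=\ker(W_n\cO_Y\to W_n\cO_E)$.
\end{itemize}
\end{corollary}
\begin{proof}
For (i), let $Y$ be the blow-up of $X_{\red}$, so that $E$ is a projective bundle over $X_{\red}$. For (ii), the Verschiebung filtration of $W_n\cI_E$ has graded pieces isomorphic to $\cI_E$ as abelian sheaves.
\end{proof}

We turn to Kawamata--Viehweg vanishing. We use generic members of linear systems in place of Bertini's theorem.

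\begin{lemma}\label{Generic}
Let $Y$ be a regular model and $C$ an snc divisor on $Y$. Suppose given finitely many line bundles, each with a finite set of generating sections. Let $A'=A[u]_{\mathfrak mA[u]}$, where $\mathfrak m$ is the maximal ideal of $A$ and $u$ consists of one indeterminate for each section. Let $B_1,\dots,B_s\subset Y_{A'}$ be the divisors of the resulting generic linear combinations. Then $Y_{A'}$ is regular and integral, and $C_{A'}+B_1+\dots+B_s$ is a reduced snc divisor.
\end{lemma}
\begin{proof}
The scheme $Y_{A'}$ is a localization of an affine space over $Y$. Locally on $Y$, one section of each line bundle is a generator. So the equations of the $B_j$ are part of a system of coordinates on this affine space.
\end{proof}

The ring $A'$ is a Noetherian local domain, faithfully flat over $A$, and its fraction field is purely transcendental over $k$. In the proofs below we may therefore replace $A$ by $A'$.

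\begin{theorem}\label{Twisted}
Let $X\subset\bP^N_k$ be defined by $r\ge0$ forms $f_i$ of positive degrees $d_i$. Let $Y$ be a regular model and $\pi:Y\to\bP^N_A$ a morphism that maps $Y_k$ birationally onto an irreducible component of $X_{\red}$. Put $H=\pi^*\cO(1)$. Let $g\in A[X_0,\dots,X_N]$ be a form of degree $b\ge0$ that does not vanish identically on $Y$, let $m$ be prime to $p$, and put $D=\frac1m\Div_Y(g)$. Suppose that $\Supp\{D\}$ is snc and that $j$ is an integer with
\[
\frac bm<j\le N-\sum d_i.
\]
Then $H^i(Y,\cO_Y(\lfloor D\rfloor-jH))=0$ for all $i$.
\end{theorem}
\begin{proof}
We first adjust the data. Replacing $(g,m)$ by $(g^n,mn)$ with $n$ prime to $p$, we may assume that $m>j$ and $m\ge3$. Use \ref{Generic} to introduce generic linear forms $l_0,\dots,l_j$. After a change of coordinates, $l_0=X_0$. Let $a\ge0$ be the largest integer with $b+ja<jm$. Then $a<m$, so multiplying $g$ by $(l_1\cdots l_j)^a$ does not change $\lfloor D\rfloor$. We have now arranged that
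\[
\theta:=j-b/m\in(0,1),
\]
so that $b>0$, and that $H_0+\Supp\{D\}$ is a reduced snc divisor, where $H_0=\Div_Y(X_0)$.

Next we express the cohomology in terms of a principal $\bQ$-divisor. Let $Y^+=Y\times_A\bP^{m-2}_A$, with function field $K^+$, and let $\zeta_1,\dots,\zeta_{m-1}$ be the coordinates on the second factor. Put
\[
\Phi=\zeta_1^m+\dots+\zeta_{m-1}^m,\qquad S=\Div(\Phi),\qquad P=\Div(\zeta_1).
\]
The divisor $S$ is smooth over $Y$, because $m$ is a unit. Let
\[
\xi=\frac g{X_0^b}\cdot\frac{\zeta_1^m}{\Phi}\in K^+,\qquad D^+=\frac1m\Div(\xi)=D-\frac bmH_0+P-\frac1mS.
\]
Then
\[
\lfloor D^+\rfloor=\lfloor D\rfloor-jH_0+P-S,\qquad\{D^+\}=\{D\}+\theta H_0+\Bigl(1-\frac1m\Bigr)S,
\]
and $\Supp\{D^+\}$ is snc. The divisor $P-S$ comes from $\cO(1-m)$, the canonical bundle of $\bP^{m-2}$. Hence
\begin{equation}\label{Kunneth}
H^i(Y,\cO_Y(\lfloor D\rfloor-jH))\cong H^{i+m-2}(Y^+,\cO_{Y^+}(\lfloor D^+\rfloor)).
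\end{equation}

Let $K^\sharp=K^+(\lambda)$, where $\lambda^m=\xi$. This extension has degree $m$, since $\xi$ has a simple pole along $S$. By \ref{SNC} and \ref{Roots}(ii), the map
\begin{equation}\label{Injection}
H^*(Y^+,\cO_{Y^+}(\lfloor D^+\rfloor))\longrightarrow H^*(Z(K^\sharp),D^+)
\end{equation}
is injective. We show that it is zero.

The field $K^\sharp$ is generated over $k$ by $x_l=X_l/X_0$ for $1\le l\le N$ and $z_s=\lambda\zeta_s/\zeta_1$ for $1\le s\le m-1$. These define a point of the scheme $U\subset\bA^{N+m-1}_k$ with equations
\[
f_i(1,x)=0\quad(1\le i\le r),\qquad z_1^m+\dots+z_{m-1}^m=g(1,x).
\]
This point lies over a generic point of $X$. The fiber of $U$ over that generic point has dimension $m-2$, which is the transcendence degree of $K^\sharp$ over $k(x)$. So our point is a generic point of $U$. Give each $x_l$ weight $m$ and each $z_s$ weight $b$. The equations have weighted degrees at most $md_i$ and $mb$, and
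\[
m\sum d_i+mb<mN+(m-1)b,
\]
because $\sum d_i+b/m<N$. Thus \ref{Affine} applies. If $G$ is the divisor with $\cO(G)$ generated by $1$, the $x_l$ and the $z_s$, then $\cO(-\frac1nG)$ has no cohomology on $Z(K^\sharp)$ for large $n$ prime to $p$.

On $Y^+$, each $x_l$ is a section of $\cO(H_0)$, and each $z_s^m=(g/X_0^b)(\zeta_s^m/\Phi)$ is a section of $\cO(bH_0+S)$. Both $H_0$ and $S$ have positive coefficients in $\{D^+\}$. So for large $n$ we have $0\le\frac1nG\le\{D^+\}$ at every point of $Z(K^\sharp)$. Equivalently,
\[
\cO(\lfloor D^+\rfloor)\subset\cO(D^+-\tfrac1nG)\subset\cO(D^+).
\]
Multiplication by $\lambda$ identifies the middle sheaf with $\cO(-\frac1nG)$. Hence \eqref{Injection} factors through zero, and the theorem follows from \eqref{Kunneth}.
\end{proof}

\begin{remark}
Taking $g=1$, we get $H^i(Y,\cO_Y(-jH))=0$ for all $i$ and $0<j\le N-\sum d_i$. Here $Y$ is a resolution of any component of $X$, whatever its singularities.
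\end{remark}

Call a complete intersection $X\subset\bP^N_k$ \emph{factorial} if its homogeneous coordinate ring is a unique factorization domain. Examples are $\bP^N$ itself and, by Grothendieck's theorem \cite[XI, 3.14]{SGA2}, every smooth complete intersection of dimension at least three.

\begin{theorem}\label{KV}
Let $X\subset\bP^N_k$ be a factorial complete intersection of dimension $n\ge1$. Let $Y$ be a regular model and $\pi:Y\to\bP^N_A$ a morphism that maps $Y_k$ birationally onto $X$. Put $H=\pi^*\cO(1)$. Let $L$ be an ample $\bQ$-divisor on $Y$ such that $\Supp\{L\}$ is snc and
\[
(K_{Y_k}+\lceil L\rceil|_{Y_k})\cdot H^{n-1}<0.
\]
Then $H^i(Y,\cO_Y(-\lceil L\rceil))=0$ for all $i$. If $A$ is a field, then equivalently $H^i(Y,\cO_Y(K_Y+\lceil L\rceil))=0$ for all $i$.
\end{theorem}
\begin{proof}
A small change in the non-integral coefficients of $L$ preserves ampleness and the round-up, so we may assume that $L$ is tame. Choose $m\ge2$ prime to $p$ such that $mL$ is integral and $mL-H$ is globally generated. By \ref{Generic}, we may assume that there is a divisor $B\sim mL-H$ such that $B+\Supp\{L\}$ is a reduced snc divisor. The purely transcendental extension of $k$ involved preserves factoriality.

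Let $d_1,\dots,d_r$ be the degrees of the equations of $X$. Since $X$ is factorial, $\pi_*(\lceil L\rceil|_{Y_k})$ is linearly equivalent to $j$ times a hyperplane section for some integer $j$. We have $j>0$ because $L$ is ample. Since $\pi_*K_{Y_k}=K_X$ and $\omega_X=\cO_X(\sum d_i-N-1)$, the numerical hypothesis says that $j\le N-\sum d_i$.

Choose an integral divisor $G\sim jH-\lceil L\rceil$ with $\pi_*(G|_{Y_k})=0$, and put
\[
D=G+(\lceil L\rceil-L)+\tfrac1mB.
\]
Then $\lfloor D\rfloor=G$, the support of $\{D\}$ is snc, and $mD\sim(mj-1)H$. So $mD$ is the divisor of a rational section $g$ of $\cO_Y((mj-1)H)$. Its push-forward to $X$ is effective and the coordinate ring of $X$ is normal, so $g$ is given by a form of degree $mj-1$ over $k$. Replacing $g$ by $a^mg$ and $G$ by $G+\Div(a)$ for a suitable nonzero $a\in A$, we may assume that $g$ has coefficients in $A$.

Now \ref{Twisted} applies, and $\lfloor D\rfloor-jH\sim-\lceil L\rceil$. The last assertion is Serre duality.
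\end{proof}

\begin{remark}
The strict inequality is needed for the vanishing of all the groups, as $Y=\bP^N$ and $L=(N+1)H$ show. By \cite{CT}, some hypothesis on $L$ is needed even for the vanishing in degrees $i<n$. We do not know the least degree at which the latter can fail.
\end{remark}

\section{Further Questions}\label{Questions}

The theorem of \cite{ENS} bounds every step of the Hodge filtration in terms of the degrees, matching the full Ax--Katz congruence. Our argument concerns only the structure sheaf.

\begin{question}
Let $(Y,E)$ be as in Theorem \ref{Main}(ii), over a perfect field of characteristic $p$, and suppose that $Y\setminus E\cong\bP^N\setminus X$. Which of the groups $H^i(Y,\Omega^s_Y(\log E)(-E))$ with $s>0$ vanish in the range given by the Ax--Katz bound?
\end{question}

The numerical hypothesis of Theorem \ref{KV} refers to a chosen morphism to a complete intersection. It implies that the adjoint divisor is not pseudo-effective, which is an intrinsic condition.

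\begin{question}
Let $Y$ be a smooth projective rational variety in characteristic $p$, and let $L$ be a nef and big $\bQ$-divisor with $\Supp\{L\}$ snc. If $K_Y+\lceil L\rceil$ is not pseudo-effective, does $\cO_Y(K_Y+\lceil L\rceil)$ have no cohomology?
\end{question}

\begin{thebibliography}{ENS92}

\bibitem[Ax64]{Ax} J.~Ax, \emph{Zeroes of polynomials over finite fields}, Amer. J. Math. \textbf{86} (1964).

\bibitem[BBE07]{BBE} P.~Berthelot, S.~Bloch and H.~Esnault, \emph{On Witt vector cohomology for singular varieties}, Compos. Math. \textbf{143} (2007).

\bibitem[BEL05]{BEL} S.~Bloch, H.~Esnault and M.~Levine, \emph{Decomposition of the diagonal and eigenvalues of Frobenius for Fano hypersurfaces}, Amer. J. Math. \textbf{127} (2005).

\bibitem[CT18]{CT} P.~Cascini and H.~Tanaka, \emph{Smooth rational surfaces violating Kawamata--Viehweg vanishing}, Eur. J. Math. \textbf{4} (2018).

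\bibitem[CL17]{CL} A.~Chatzistamatiou and M.~Levine, \emph{Torsion orders of complete intersections}, Algebra Number Theory \textbf{11} (2017).

\bibitem[CR15]{CR} A.~Chatzistamatiou and K.~R\"ulling, \emph{Vanishing of the higher direct images of the structure sheaf}, Compos. Math. \textbf{151} (2015).

\bibitem[DD90]{DD} P.~Deligne and A.~Dimca, \emph{Filtrations de Hodge et par l'ordre du p\^ole pour les hypersurfaces singuli\`eres}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{23} (1990).

\bibitem[DI87]{DI} P.~Deligne and L.~Illusie, \emph{Rel\`evements modulo $p^2$ et d\'ecomposition du complexe de de Rham}, Invent. Math. \textbf{89} (1987).

\bibitem[Esn90]{Esnault} H.~Esnault, \emph{Hodge type of subvarieties of $\bP^n$ of small degrees}, Math. Ann. \textbf{288} (1990).

\bibitem[ELW15]{ELW} H.~Esnault, M.~Levine and O.~Wittenberg, \emph{Index of varieties over Henselian fields and Euler characteristics of coherent sheaves}, J. Algebraic Geom. \textbf{24} (2015).

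\bibitem[ENS92]{ENS} H.~Esnault, M.~Nori and V.~Srinivas, \emph{Hodge type of projective varieties of low degree}, Math. Ann. \textbf{293} (1992).

\bibitem[Har98]{Hara} N.~Hara, \emph{A characterization of rational singularities in terms of injectivity of Frobenius maps}, Amer. J. Math. \textbf{120} (1998).

\bibitem[Ish26]{Ishii} S.~Ishii, \emph{Kawamata--Viehweg and Lipman's vanishings for sequences of blow-ups at regular closed points}, arXiv:2610.26518.

\bibitem[IY26]{IY} R.~Ishizuka and S.~Yoshikawa, \emph{On Lipman's vanishing conjecture}, arXiv:2612.26046.

\bibitem[Kat71]{Katz} N.~M.~Katz, \emph{On a theorem of Ax}, Amer. J. Math. \textbf{93} (1971).

\bibitem[Kov00]{Kovacs} S.~J.~Kov\'acs, \emph{A characterization of rational singularities}, Duke Math. J. \textbf{102} (2000).

\bibitem[Lan52]{Lang} S.~Lang, \emph{On quasi algebraic closure}, Ann. of Math. (2) \textbf{55} (1952).

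\bibitem[MO05]{MO} K.~Matsuki and M.~Olsson, \emph{Kawamata--Viehweg vanishing as Kodaira vanishing for stacks}, Math. Res. Lett. \textbf{12} (2005).

\bibitem[vdP82]{vdP} M.~van der Put, \emph{Cohomology on affinoid spaces}, Compositio Math. \textbf{45} (1982).

\bibitem[RG71]{RG} M.~Raynaud and L.~Gruson, \emph{Crit\`eres de platitude et de projectivit\'e}, Invent. Math. \textbf{13} (1971).

\bibitem[Roi80]{Roitman} A.~A.~Roitman, \emph{Rational equivalence of zero-dimensional cycles}, Mat. Zametki \textbf{28} (1980).

\bibitem[Sch07]{Schwede} K.~Schwede, \emph{A simple characterization of Du Bois singularities}, Compos. Math. \textbf{143} (2007).

\bibitem[SGA2]{SGA2} A.~Grothendieck, \emph{Cohomologie locale des faisceaux coh\'erents et th\'eor\`emes de Lefschetz locaux et globaux}, North-Holland, 1968.

\bibitem[Sta]{Stacks} The Stacks Project Authors, \emph{The Stacks Project}.

\bibitem[Tot19]{Totaro} B.~Totaro, \emph{The failure of Kodaira vanishing for Fano varieties, and terminal singularities that are not Cohen--Macaulay}, J. Algebraic Geom. \textbf{28} (2019).

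\bibitem[ZS60]{ZS} O.~Zariski and P.~Samuel, \emph{Commutative Algebra, Vol. II}, Van Nostrand, 1960.

\end{thebibliography}

\end{document}
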